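\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\usepackage[margin=1.1in]{geometry}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\GL{{\rm GL}}
\def\PGL{{\rm PGL}}
\def\Aut{{\rm Aut}}
\def\Vol{{\rm Vol}}
\def\Sel{{\rm Sel}}
\def\ob{{\rm ob}}
\def\sq{{\rm sq}}
\def\cov{{\rm covol}}
\def\B{{\mathcal B}}
\def\U{{\mathcal U}}
\def\RR{{\mathcal R}}
\def\g{{\mathfrak g}}
\def\m{{\mathfrak m}}
\def\n{{\mathfrak n}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}
\newenvironment{customproof}[1]{\par\noindent{\bf Proof of #1:}}{$\Box$ \vspace{2 ex}}

\title{The average size of $2$-Selmer groups of elliptic curves\\ with coefficients in skew boxes}
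\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the average size of the $2$-Selmer group of the elliptic curves $y^2=x^3+Ax+B$ with $|A|\le X$ and $|B|\le Y$ tends to $3$ throughout the range $Y^{\delta}\le X\le Y^{4-\delta}$. Hence the average rank is at most $1.5$ for every height $\max(|A|,|B|^{\kappa})$ with $0<\kappa<4$. As $\kappa$ approaches $4$, the size of the family approaches the square root of the number of curves of the same naive height. The proof places a localized fundamental domain for binary quartic forms inside a single flat convex region, and controls its lattice points with a Margulis function. The uniformity estimate needed for the exact average comes from Poitou--Tate duality.
\end{abstract}

\section{Introduction}
We write each elliptic curve over $\Q$ in its unique model $E_{A,B}:y^2=x^3+Ax+B$, where $A,B\in\Z$ and no prime satisfies both $p^4\mid A$ and $p^6\mid B$. The conjectures of Goldfeld \cite{Go} and Katz--Sarnak \cite{KS} predict that the average rank is $1/2$, and the model of Poonen--Rains \cite{PR} predicts that $\Sel_2(E)$ has $3$ elements on average. Neither prediction should depend on the relative sizes of $A$ and $B$.

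The proofs do depend on them. Bhargava and Shankar \cite{BS} obtained the average $3$ for the naive height, that is, over boxes $|A|\le X$, $|B|\le Y$ with $X^3\asymp Y^2$. Boxes of any other shape contain a vanishing proportion of the curves of their naive height, and the corresponding regions of binary quartic forms are thin. Janbazi \cite{Ja} treated the square boxes $X=Y$ and proved that the average is at most $3$. Other thin families have been studied by Ruth \cite{Ru} and Alp\"oge \cite{Al}, who treat $A=0$ with the circle method, by Xiao \cite{Xi}, who counts the quartic forms attached to $B=0$, and by Shankar, Shankar and Wang \cite{SSW}, who order certain families by conductor.

In this paper we determine the average for all boxes satisfying
\begin{equation}\label{range}
Y^{\delta}\le X\le Y^{4-\delta},
\end{equation}
where $\delta\in(0,1/2)$ is fixed and arbitrarily small.

\begin{theorem}\label{main}
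Let $X,Y\to\infty$ subject to \eqref{range}. Then the average size of $\Sel_2(E_{A,B})$, over the elliptic curves with $|A|\le X$ and $|B|\le Y$, tends to $3$.
\end{theorem}

The same holds in every large family defined by congruence conditions; see Theorem \ref{large}. The inequality $2\,{\rm rank}\,E(\Q)\le\#\Sel_2(E)$ gives the following consequence.

\begin{cor}\label{heights}
Let $0<\kappa<4$. When elliptic curves over $\Q$ are ordered by $\max(|A|,|B|^{\kappa})$, the average size of the $2$-Selmer group is $3$, and the average rank is at most $1.5$.
\end{cor}

The orderings of \cite{BS} and \cite{Ja} correspond to $\kappa=2/3$ and $\kappa=1$. Near $\kappa=4$ we average over about $X^{5/4}$ of the $X^{5/2}$ curves of naive height $O(X^3)$.

Elements of $\Sel_2(E_{A,B})$ are represented by integral binary quartic forms whose invariants $I$ and $J$ are fixed multiples of $A$ and $B$ \cite{BSD}. Theorem \ref{main} therefore rests on a count of such forms. Put $\Delta=(4I^3-J^2)/27$.

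\begin{theorem}\label{classes}
Let $h^{(i)}_{I,J}$ be the number of $\GL_2(\Z)$-classes of irreducible integral binary quartic forms with invariants $I,J$ and with $4-2i$ real roots. Put $n_0=4$ and $n_1=n_2=2$. In the range \eqref{range},
\[
\sum_{|I|\le X,\ |J|\le Y}h^{(i)}_{I,J}=\frac{2\zeta(2)}{27n_i}\,\Vol\big\{(I,J)\in\R^2:|I|\le X,\ |J|\le Y,\ (-1)^i\Delta>0\big\}+o(XY).
\]
\end{theorem}

\subsection{Methods of Proofs}
The harder case is $Y^2=o(X^3)$. Put $T=X^{1/2}$. We must count forms of size $T$ within distance $Y/T^2$ of the cubic cone $J=0$. For square boxes this distance is about $1$, and \cite{Ja} applies Poisson summation in two of the five variables. For us it can be nearly as small as $T^{-3/2}$.

The cone $J=0$ is the closure of the set of sums of two fourth powers. It is ruled by planes along which its tangent space is constant. Consequently, with $\rho^2=Y/T^3$, we have $|J|\ll Y$ on the whole convex region
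\[
|a|,|e|\le T,\qquad |b|,|d|\le T\rho,\qquad |c|\le T\rho^2
\]
of forms $ax^4+bx^3y+cx^2y^2+dxy^3+ey^4$. This region has volume about $Y^2/T$, which is large exactly when $Y$ is large compared with $X^{1/4}$. We run Bhargava's averaging method with a kernel so narrow that only this one region, or a complex twist of it, appears.

We then have to show that the lattices $g^{-1}V_\Z$, for $g\in\PGL_2(\Z)\backslash\PGL_2(\R)$, usually have a basis that is very short relative to this region, and that the exceptional lattices carry few points. Both facts follow from an upper bound for the mean number of lattice points in a slightly smaller region (Proposition \ref{margulis}). The outcome is that almost all the forms we count lie in five-dimensional progressions which generate $V_\Z$. On these progressions it is easy to impose congruence conditions.

Covering a neighborhood of a manifold by flat boxes is an idea of Elkies \cite{El} and Beresnevich \cite{Be}; see also \cite{BY,Sm}. Our mean value bound uses the functions and the system of inequalities of Eskin, Margulis and Mozes \cite{EMM}, iterated as in \cite{EM}. For comparison, Huang's theorem \cite{Hu} on cones with the maximal number of nonzero curvatures reaches the distance $T^{-1+\epsilon}$, which would correspond to $\kappa<2$. The degeneracy of $J=0$ is what allows us to go further.

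To obtain the exact average we also need a uniformity estimate. For square boxes, such an estimate is posed as a problem in \cite[\S4.3]{Ja}.

\begin{theorem}\label{unif}
Fix $Q\ge1$. In the range \eqref{range}, consider the $\GL_2(\Z)$-classes of integral binary quartic forms with $\Delta\ne0$, with no rational linear factor, and with $|I|\le X$ and $|J|\le Y$. The number of these for which $p^2\mid\Delta$ for some prime $p>Q$ is $O(XY/Q)+o(XY)$.
\end{theorem}

The geometric sieve of Ekedahl \cite{Ek} handles the forms for which $p^2\mid\Delta$ is forced by the reduction modulo $p$. Bhargava \cite{Bh} treats the remaining points of several representations by moving them into this locus within their rational orbits. For quartic forms with $p^2\,\|\,\Delta$ this is not possible. We change the rational orbit instead. We alter one local condition in the Selmer group, in the manner of Kramer \cite{Kr} and Mazur--Rubin \cite{MR}, and global duality produces enough forms to which the geometric sieve applies.

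\begin{remark}
\textnormal{At $X=Y^4$ the flat region has bounded volume, and our argument stops. We do not treat $\kappa\ge4$, and in particular we do not treat the families with $B$ fixed.}
\end{remark}

In Section \ref{sec2} we set up the averaging and remove the cusp. In Section \ref{sec3} we prove the mean value bound and deduce equidistribution. Section \ref{sec4} contains the proofs of Theorems \ref{classes} and \ref{unif}, and Section \ref{sec5} contains the proof of Theorem \ref{main}.

\section{Counting classes of integral quartic forms in a box}\label{sec2}
Let $V$ be the space of forms $f=ax^4+bx^3y+cx^2y^2+dxy^3+ey^4$. The group $\PGL_2$ acts by $\gamma\cdot f(x,y)=f((x,y)\gamma)/\det(\gamma)^2$. This action preserves volume and the invariants
\[
I=12ae-3bd+c^2,\qquad J=72ace+9bcd-27ad^2-27eb^2-2c^3.
\]
Write $G=\PGL_2(\R)$ and $\Gamma=\PGL_2(\Z)$, and let $\g$ be the Lie algebra of $G$. The real forms with $\Delta\neq0$ fall into four sets $V^{(i)}$, $i\in\{0,1,2+,2-\}$: those with four real roots, those with two, the positive definite forms and the negative definite forms. The set $V^{(i)}$ contains one $G$-orbit for each $(I,J)$ with $(-1)^i\Delta>0$. The stabilizers have order $n_1=2$ and $n_0=n_{2\pm}=4$ \cite[\S2.1]{BS}. Put $c_i=2\zeta(2)/(27n_i)$.

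Let $V_\Z^*$ be the set of integral forms with $\Delta\ne0$ and no rational linear factor. For a $\Gamma$-invariant function $\phi:V_\Z\to[0,1]$ and a function $\psi\ge0$ on $\R^2$ of bounded support, define
\[
N^{(i)}(\phi,\psi)=\sum_{f\in\Gamma\backslash(V_\Z^*\cap V^{(i)})}\frac{\phi(f)}{\#\Aut_\Z(f)}\,\psi\Big(\frac{I(f)}X,\frac{J(f)}Y\Big).
\]
Here $\Aut_\Z(f)$ is the stabilizer of $f$ in $\Gamma$, which has order at most $4$.

All limits are taken along a sequence of pairs $X,Y\to\infty$ satisfying \eqref{range}. It is enough to prove our theorems along subsequences, so we assume that $Y^2/X^3\to\ell\in[0,\infty]$. Put $\eta=\delta/200$. There are three cases, with the following parameters.
\[
\begin{array}{c|c|c|c|c}
\text{Case}&\ell&T&\rho&t_0\\ \hline
\text{(J)}&0&X^{1/2}&(Y/T^3)^{1/2}&T^{1/8+\eta}\\
\text{(I)}&\infty&Y^{1/3}&(X/T^2)^{1/2}&T^{\eta}\\
\text{(N)}&0<\ell<\infty&X^{1/2}&1&T^{\eta}
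\end{array}
\]
In the first two cases $\rho\to0$, and \eqref{range} gives
\begin{equation}\label{Trho}
T\rho\ge T^{-1/4+12\eta}\ \text{ in case (J)},\qquad T\rho\ge T^{300\eta}\ \text{ in cases (I) and (N)}.
\end{equation}
Let $\Omega^{(i)}$ be the limiting range of $(I/X,J/Y)$ on $V^{(i)}$. For $\ell<\infty$ it is $\{z\in\R^2:(-1)^i(4z_1^3-\ell z_2^2)>0\}$. For $\ell=\infty$ it is $\{z_2\ne0\}$ if $i=1$, and is empty otherwise.

Put $P=\lfloor T^{\eta/4}\rfloor$. A \textit{block} is a set
\[
\{f_0+k_1v_1+\dots+k_5v_5:\ k_j\in\Z,\ 0\le k_j<P^2\},
\]
where $f_0\in V_\Z$, the $v_j$ form a basis of $V_\Z$, and all coefficients of $f_0$ and of the $v_j$ are at most $T^3$ in absolute value. We allow $\phi$ to depend on $(X,Y)$. Let $\phi_-$ be the lower limit of the smallest mean value of $\phi$ on a block, and let $\phi_+$ be the upper limit of the largest. Our main counting result reduces densities of orbits to densities on blocks.

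\begin{theorem}\label{blocks}
For every fixed compact rectangle $\RR\subset\R^2$,
\[
c_i\,\phi_-\Vol(\RR\cap\Omega^{(i)})+o(1)\ \le\ \frac{N^{(i)}(\phi,1_\RR)}{XY}\ \le\ c_i\,\phi_+\Vol(\RR\cap\Omega^{(i)})+o(1).
\]
\end{theorem}

The proof is completed in \S\ref{rect}. Implied constants may depend on $\delta$, on the test functions, and on an arbitrarily small $\epsilon>0$.

\subsection{Localizing the averaging}\label{local}
Fix $i$ and a point $z\in\Omega^{(i)}$. We choose two forms $F,F'$ and decompositions $V_\R=V^0\oplus V^1\oplus V^2$ and $\g=\m\oplus\n$. Recall that at any form $F$ with $\Delta(F)\ne0$, the differentials of $I$ and $J$ are independent and their common kernel is $\g F$.

\medskip\noindent\textbf{Case (J).} For $i=2\pm$, $1$, $0$ respectively, take
\[
(F,q)=(\pm(x^4+y^4),\,xy),\quad (x^4-y^4,\,xy),\quad (x^4-6x^2y^2+y^4,\,x^2+y^2),
\]
and put $F'=q^2$. Factor $q=\xi\xi'$ over $\C$. Let $V^0,V^1,V^2,\m,\n$ be the real points of
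\[
\langle\xi^4,\xi'^4\rangle,\quad\langle\xi^3\xi',\xi\xi'^3\rangle,\quad\langle q^2\rangle,\quad\langle\xi\partial_\xi-\xi'\partial_{\xi'}\rangle,\quad\langle\xi'\partial_\xi,\xi\partial_{\xi'}\rangle.
\]
Then $I(uF+wF')=I(F)u^2+I(F')w^2$ and $J(uF+wF')=Cu^2w+J(F')w^3$, where $C\ne0$ and $I(F)$ has the sign of $z_1$.

\medskip\noindent\textbf{Case (I).} Take $F=x^3y+y^4$ and $F'=xy^3$, so that $I(uF+wF')=-3uw$ and $J(uF+wF')=-27u^3$. Put $V^0=\R F$, $V^1=\g F$, $V^2=\R F'$, $\m=0$ and $\n=\g$.

\medskip\noindent\textbf{Case (N).} Take $F\in V^{(i)}$ with invariants $(z_1,\ell^{1/2}z_2)$, and take $F'\notin\R F+\g F$. Put $V^0=V_\R$, $\m=\g$ and $\n=0$.

\medskip
In each case $\m$ preserves every $V^j$, and
\begin{equation}\label{span}
V^0+V^2=\R F\oplus\m F\oplus\R F',\qquad V^1=\n F.
\end{equation}
Choose a Euclidean norm for which the $V^j$ are orthogonal, with unit ball $\U$. Let $D_\rho$ act on $V^j$ by $\rho^j$. Our flat region is
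\[
\B=TD_\rho\,\U .
\]
An element $Z\in\n$ maps $V^0$ into $V^1$. Let $Z^+$ be the part of $Z$ that raises the index $j$ by one. Then, for bounded $Z$,
\begin{equation}\label{limit}
D_\rho^{-1}\exp(\rho Z)D_\rho=\exp(Z^+)+O(\rho),
\end{equation}
and the same estimate holds for derivatives in $Z$.

Consider the map
\[
\Phi(Z,Z',u,w)=\exp(\rho Z)\exp(Z')\,(TuF+T\rho^2wF'),\qquad Z\in\n,\quad Z'\in\m .
\]
The normalized invariants $(I/X,J/Y)$ of this form depend only on $(u,w)$. By the formulas above they converge, with their derivatives, to a map which is a local diffeomorphism at a point $(u_0,w_0)$ lying over $z$. Here $u_0\neq0$. We take $u_0>0$ in case (J), and $(u_0,w_0)=(1,0)$ in case (N). By \eqref{limit}, the map $(TD_\rho)^{-1}\Phi$ converges in the same sense to $\exp(Z^+)\exp(Z')(uF+wF')$. By \eqref{span}, this is a local diffeomorphism at $(0,0,u_0,w_0)$.

Hence, on a fixed neighborhood of this point and for large $T$, the map $(TD_\rho)^{-1}\Phi$ is a diffeomorphism onto its image, and it and its inverse have bounded derivatives. Let $\theta\ge0$ be a nonzero smooth function on $\n\times\m$ supported sufficiently near $0$. Let $\psi\ge0$ be smooth and supported sufficiently near $z$. Define $W$ on the image of our neighborhood by
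\[
W\big(\Phi(Z,Z',u,w)\big)=\theta(Z,Z')\,\psi(I/X,J/Y),
\]
and put $W=0$ elsewhere. Then $W$ is supported in a bounded dilate of $\B$, and it has a bounded Lipschitz constant for the norm whose unit ball is $\B$.

Normalize Haar measure so that $\Vol(\Gamma\backslash G)=2\zeta(2)$. Lebesgue measure on $V_\R$ is then locally $\frac1{27}dg\,dI\,dJ$ \cite[\S2.4]{BS}. Let $\Theta$ be the integral over $G$ of the function $\exp(\rho Z)\exp(Z')\mapsto\theta(Z,Z')$. Since $\Theta\asymp\rho^{\dim\n}$, in all three cases we have
\begin{equation}\label{volume}
\int_{V_\R}W=\frac{\Theta XY}{27}\int_{\R^2}\psi,\qquad \Vol(\B)\asymp\Theta XY.
\end{equation}
For $f\in V^{(i)}$ we have $\int_GW(g^{-1}f)\,dg=n_i\Theta\,\psi(I(f)/X,J(f)/Y)$. Unfolding each $\Gamma$-orbit gives the averaging formula
\begin{equation}\label{average}
N^{(i)}(\phi,\psi)=\frac1{n_i\Theta}\int_{\Gamma\backslash G}\ \sum_{f\in V_\Z^*}\phi(f)\,W(g^{-1}f)\,dg .
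\end{equation}

\subsection{Removing the cusp}
Represent $g\in\Gamma\backslash G$ in Gauss's fundamental domain, and let ${\rm diag}(t^{-1},t)$, with $t=t(g)\gg1$, be its torus component. We use the following standard facts. The set where $t(g)\ge t$ has measure $O(t^{-2})$. We have $t(gh)\asymp t(g)$ for $h$ in a compact set. The successive minima of $g^{-1}V_\Z$ are comparable to $t^{-4},t^{-2},1,t^2,t^4$. Finally, $|g^{-1}f|\ll T$ implies
\begin{equation}\label{skew}
a\ll Tt^{-4},\quad b\ll Tt^{-2},\quad c\ll T,\quad d\ll Tt^2,\quad e\ll Tt^4 .
\end{equation}

\begin{proposition}\label{cusp}
The set where $t(g)>t_0$ contributes $O(XYT^{-\eta})$ to \eqref{average}.
\end{proposition}
\begin{proof}
Each orbit contributes $O(1)$ to the whole of \eqref{average}. So it suffices to count, for each dyadic $t\gg t_0$, the orbits in $V_\Z^*$ with $I\ll X$ and $J\ll Y$ that have a representative satisfying \eqref{skew}. Every form in $V^*_\Z$ has $ae\ne0$, so $t\ll T^{1/4}$.

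If $f$ satisfies \eqref{skew}, then so do the distinct forms $f(x+ny,y)$ with $|n|\le t^2$. At most three of them have $bc=0$. The number of orbits is therefore $O(t^{-2}M_t)$, where $M_t$ is the number of integral forms satisfying \eqref{skew} with $abce\ne0$, $I\ll X$ and $J\ll Y$.

In cases (I) and (N) we argue as in \cite{Al}. The values of $b,c,d,I$ determine the nonzero integer $ae$. Thus $M_t\ll XT^{3+\epsilon}\ll XYT^\epsilon$, which is enough.

In case (J), put $H=8ac-3b^2$, so that
\[
J=9eH-27ad^2+9bcd-2c^3 .
\]
The pair $(H,b)$ determines $(a,c)$ up to $O(T^\epsilon)$ choices. If $H=0$, then $J\ll Y$ confines $d$ to $O(Y^{1/2})$ values. These forms contribute $O(T^{2+\epsilon}Y^{1/2}t^2)$ to $M_t$.

Suppose $H\ne0$, and fix $a,b,c$ and $J$. Then $d$ determines $e$. If $d_0$ and $d_0+h$ are two possible values of $d$, then $H\mid h(27ah+\beta)$, where $\beta=54ad_0-9bc$. Write $H=H_1H_2$ with $H_1=\gcd(H,h)$. Then $H_2\mid 27ah+\beta$. So, given $H_1$, the integer $h$ lies in one class modulo $H/l$, where $l=\gcd(H_2,27aH_1)$.

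Now $l^2$ divides both $H^2$ and $27aH$, and $\gcd(H,27a)\mid81b^2$. Hence $l^2\mid81b^2H$, so $l\mid 9b\,\sq(H)$, where $\sq(H)^2$ is the largest square dividing $H$. Since also $l\mid H$, we get $l\le9\,\sq(H)\gcd(H,b)$. The number of possible $d$ is thus
\[
\ll T^\epsilon\Big(1+Tt^2\,\frac{\sq(H)\gcd(H,b)}{|H|}\Big).
\]
There are $O(T^3t^{-6})$ triples $(a,b,c)$, and
\[
\sum_{0<|H|\ll T^2}\frac{\sq(H)}{|H|}\sum_{0<|b|\ll Tt^{-2}}\gcd(H,b)\ll T^{1+\epsilon}t^{-2}.
\]
Summing over the $O(Y)$ values of $J$, we find
\[
t^{-2}M_t\ll T^\epsilon\big(YT^3t^{-8}+YT^2t^{-2}+Y^{1/2}T^2\big).
\]
As $X=T^2$, $t\gg T^{1/8+\eta}$ and $Y\ge T^{1/2}$, the proposition follows.
\end{proof}

\subsection{Reducible forms}
The vectors $v_j$ defining a block are a basis of $V_\Z$, and $P\to\infty$. Blocks are therefore equidistributed modulo any fixed integer, uniformly in the block. Call $f\in V_\Z$ \textit{generic} if both $f$ and its resolvent $x^3-3Ix+J$ are irreducible over $\Q$. A generic form lies in $V_\Z^*$ and has trivial stabilizer in $\PGL_2(\Q)$.

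\begin{lemma}\label{generic}
The proportion of non-generic forms in a block is $o(1)$, uniformly in the block.
\end{lemma}
\begin{proof}
A form is generic if it is irreducible modulo one prime, and is a linear form times an irreducible cubic modulo another prime $p>3$. Each of these splitting types has density bounded below independently of the prime. Apply equidistribution modulo the product of the first $k$ primes, and let $k\to\infty$.
\end{proof}

\section{Equidistribution of integral quartic forms in flat regions}\label{sec3}
In this section we prove the smooth version of Theorem \ref{blocks}.

\begin{theorem}\label{smooth}
If $\psi\ge0$ is smooth and compactly supported in $\Omega^{(i)}$, then
\[
c_i\,\phi_-\int\psi+o(1)\le\frac{N^{(i)}(\phi,\psi)}{XY}\le c_i\,\phi_+\int\psi+o(1).
\]
\end{theorem}

The main input is the following bound. It holds for every lattice, which will let us apply it high in the cusp.

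\begin{proposition}\label{margulis}
Take the decomposition of case \textnormal{(J)} or \textnormal{(I)}. For $\epsilon>0$ and $0<\rho\le1$ there is a probability measure $\nu$ on $G$, supported in a compact set independent of $\rho$, such that every lattice $\Lambda\subset V_\R$ satisfies
\[
\int\#\big(\Lambda\cap h\rho^{-1}D_\rho\U\big)\,d\nu(h)\ll_\epsilon\rho^{-\epsilon}\Big(\#(\Lambda\cap\U)+\frac{\Vol(\rho^{-1}D_\rho\U)}{\cov(\Lambda)}\Big).
\]
\end{proposition}

\subsection{Bounds in exterior powers}
Give $V^0,V^1,V^2$ the weights $1,0,-1$, and extend the weights additively to $\wedge^kV_\R$. The operator $S_\sigma=\sigma D_\sigma^{-1}$ acts in weight $j$ by $\sigma^j$. The weights lie in $[-1,2]$ in case (J) and in $[-1,1]$ in case (I). The derivation $Z^+$ lowers weights by one. Let $\pi$ be the projection onto the weights at most $0$.

\begin{lemma}\label{algebra}
Let $1\le k\le4$ and $0\ne w\in\wedge^kV_\R$.
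\begin{itemize}
\item[\textnormal{(a)}] If $w$ has weight $1$, then $Z^+w\ne0$ for some $Z\in\n$.
\item[\textnormal{(b)}] If $w$ has weight $2$, then for some linear functional $\lambda$, the function $Z\mapsto\lambda((Z^+)^2w)$ is a nondegenerate quadratic form on the plane $\n$.
\end{itemize}
\end{lemma}
\begin{proof}
In case (I), only (a) arises, and $w=F\wedge\omega$ with $\omega\in\wedge^{k-1}V^1$. The two terms of $Z^+w=ZF\wedge\omega+F\wedge Z^+\omega$ cannot cancel. If $k\le3$, the first is nonzero for some $Z$, since $\g F=V^1$ has dimension $3$. If $k=4$, the second is nonzero as soon as $Z^+V^1\ne0$. Such a $Z$ exists, because otherwise $V^0+V^1$ would be a subrepresentation of the irreducible representation $V_\R$.

In case (J), both assertions say that a certain polynomial is not identically zero, so we may check them over $\C$. Use the basis
\[
e_1=\xi^4,\quad e_1'=\xi'^4,\quad e_0=4\xi^3\xi',\quad e_0'=4\xi\xi'^3,\quad e_{-1}=12q^2,
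\]
indexed by weight. For $Z=s\,\xi'\partial_\xi+s'\,\xi\partial_{\xi'}$ we have
\[
Z^+e_1=se_0,\quad Z^+e_0=se_{-1},\quad Z^+e_1'=s'e_0',\quad Z^+e_0'=s'e_{-1}.
\]

Part (a) is clear for $k=1$. For $k=2$, write $w=v\wedge e_1+v'\wedge e_1'$ with $v,v'\in V^1$. The terms of $Z^+w$ involving $e_{-1}$ are $Z^+v\wedge e_1+Z^+v'\wedge e_1'$, and they vanish for all $Z$ only if $v=v'=0$. For $k=3$, write $w=e_0\wedge e_0'\wedge v+\gamma\,e_{-1}\wedge e_1\wedge e_1'$ with $v\in V^0$. The coefficient of $s$ in $Z^+w$ is $e_{-1}\wedge(e_0'\wedge v+\gamma\,e_0\wedge e_1')\ne0$. For $k=4$, write $w=e_{-1}\wedge v\wedge e_1\wedge e_1'$ with $v\in V^1$. Then $Z^+w=e_{-1}\wedge v\wedge(se_0\wedge e_1'+s'e_1\wedge e_0')$, which is not identically zero.

For (b), we compute coefficients of $\frac12(Z^+)^2w$, the weight $0$ part of $\exp(Z^+)w$. Up to scaling, there are three possibilities.
\begin{itemize}
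\item $w=e_1\wedge e_1'$. The coefficient of $e_0\wedge e_0'$ is $ss'$.
\item $w=(\alpha e_0+\beta e_0')\wedge e_1\wedge e_1'$. Up to sign, the coefficients of $e_{-1}\wedge e_0\wedge e_1'$ and $e_{-1}\wedge e_0'\wedge e_1$ are $s(\alpha s/2+\beta s')$ and $s'(\beta s'/2+\alpha s)$. The first is nondegenerate if $\beta\ne0$, and the second if $\alpha\ne0$.
\item $w=e_0\wedge e_0'\wedge e_1\wedge e_1'$. Up to sign, the two coefficients are $s^2/2$ and $s'^2/2$, whose sum is nondegenerate.
\end{itemize}
This proves the lemma.
\end{proof}

\begin{lemma}\label{integral}
For $1\le k\le4$, every unit vector $w\in\wedge^kV_\R$, and $0<\sigma\le1/2$,
\[
\int_{Z\in\n,\ |Z|\le1}\frac{dZ}{|\pi\exp(Z^+)w|+\sigma^2}\ll\log^2(1/\sigma).
\]
\end{lemma}
\begin{proof}
Let $w_j$ be the weight $j$ part of $w$. The weight $0$ part of $\exp(Z^+)w$ is
\[
\omega(Z)=w_0+Z^+w_1+\tfrac12(Z^+)^2w_2 .
\]
Choose a small constant $\gamma_1>0$, and then a much smaller constant $\gamma_2>0$.

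If $|w_1|\le\gamma_1$ and $|w_2|\le\gamma_2$, then $\exp(Z^+)w$ has norm $\gg1$ and its part of positive weight is $O(\gamma_1)$. The integrand is then bounded.

If $|w_1|>\gamma_1$ and $|w_2|\le\gamma_2$, use Lemma \ref{algebra}(a) and compactness. They give a unit functional $\lambda$ and a fixed direction in which $\lambda(\omega(Z))$ has derivative $\gg1$ throughout the unit ball. So $|\lambda(\omega(Z))|\le\tau$ on a set of measure $O(\tau)$.

If $|w_2|>\gamma_2$, use Lemma \ref{algebra}(b) and compactness. They give a unit functional $\lambda$ for which the quadratic part of $\lambda(\omega(Z))$ lies in a fixed compact set of nondegenerate binary forms. After a translation and a linear change of variables of bounded distortion, this polynomial is $\pm(x^2+y^2)+C$ or $xy+C$. On any disc of bounded radius, it is at most $\tau$ in absolute value on a set of measure $O(\tau\log(2/\tau))$, for $\tau\le1$.

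In the last two cases the lemma follows by summing over dyadic $\tau\in[\sigma^2,1]$.
\end{proof}

\subsection{The mean number of lattice points}
\begin{customproof}{Proposition \ref{margulis}}
Let $\alpha_k(\Lambda)$ be the largest value of $1/\cov(L)$ over primitive sublattices $L\subset\Lambda$ of rank $k$. Thus $\alpha_0=1$ and $\alpha_5=1/\cov(\Lambda)$. By Minkowski's second theorem, $\#(\Lambda\cap\U)\asymp\max_k\alpha_k(\Lambda)$. We also use the inequality \cite[Lemma 5.6]{EMM}
\begin{equation}\label{submod}
\cov(L\cap L')\,\cov(L+L')\le\cov(L)\,\cov(L').
\end{equation}

Fix a small $\sigma$, to be chosen in terms of $\epsilon$. At the cost of a constant depending on $\sigma$, we may assume that $\rho=\sigma^m$. Let $Z_0,Z_1,\dots$ be independent and uniformly distributed in the unit ball of $\n$. Put
\[
h_j=\exp(-Z_0)\exp(-\sigma Z_1)\cdots\exp(-\sigma^{j-1}Z_{j-1}),\qquad\Lambda_j=S_\sigma^jh_j^{-1}\Lambda .
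\]
The $h_j$ lie in a fixed compact set. Let $\nu$ be the distribution of $h_m$. The integral to be bounded is the expectation of $\#(\Lambda_m\cap\U)$.

By \eqref{limit}, we have $\Lambda_{j+1}=g_j\Lambda_j$, where $g_j=S_\sigma(\exp(Z_j^+)+O(\sigma^j))$ depends only on $Z_j$. On every exterior power, $g_j^{\pm1}$ has norm at most some $\varpi\ll\sigma^{-2}$. For $j\ge2$ and a unit vector $w\in\wedge^kV_\R$, we have both $|g_jw|\gg\sigma^2$ and $|g_jw|\ge|\pi\exp(Z_j^+)w|-O(\sigma^2)$. So Lemma \ref{integral} gives
\begin{equation}\label{step}
{\mathbb E}\,|g_jw|^{-1}\ll\log^2(1/\sigma)\qquad(1\le k\le4,\ j\ge2),
\end{equation}
with a constant independent of $\sigma$.

Put $\tau=\varpi^{-2}$ and $M(\Lambda)=\max_{0\le k\le5}\tau^{k(5-k)}\alpha_k(\Lambda)$. Fix $\Lambda_j$. For $1\le k\le4$, let $L_k$ realize $\alpha_k(\Lambda_j)$. If every other primitive sublattice of rank $k$ has covolume greater than $\varpi^2\cov(L_k)$, then $\alpha_k(\Lambda_{j+1})=1/\cov(g_jL_k)$. Otherwise \eqref{submod} gives $\alpha_k^2\le\varpi^2\alpha_{k-l}\alpha_{k+l}$ at $\Lambda_j$, for some $l\ge1$. In that case
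\[
\tau^{k(5-k)}\alpha_k(\Lambda_{j+1})\le\varpi\,\tau^{k(5-k)}\alpha_k(\Lambda_j)\le\varpi^2\tau^{l^2}M(\Lambda_j)\le M(\Lambda_j).
\]
Therefore
\[
M(\Lambda_{j+1})\le M(\Lambda_j)+\alpha_5(\Lambda_{j+1})+\sum_{k=1}^4\frac{\tau^{k(5-k)}}{\cov(g_jL_k)} .
\]
Take expectations using \eqref{step}, and choose $\sigma$ so small that the resulting factor $O(\log^2(1/\sigma))$ is at most $\sigma^{-\epsilon/2}$. For $j\ge2$ we obtain
\[
{\mathbb E}\,M(\Lambda_{j+1})\le\sigma^{-\epsilon/2}\,{\mathbb E}\,M(\Lambda_j)+\alpha_5(\Lambda_{j+1}).
\]
The first two steps multiply $M$ by at most $\varpi^2$. Since $\det S_\sigma\le1$, the numbers $\alpha_5(\Lambda_j)$ are nondecreasing, and $\alpha_5(\Lambda_m)\asymp\Vol(\rho^{-1}D_\rho\U)/\cov(\Lambda)$. Iterating gives ${\mathbb E}\,M(\Lambda_m)\ll_\sigma\rho^{-\epsilon/2}(M(\Lambda)+m\alpha_5(\Lambda_m))$, and the proposition follows.
\end{customproof}

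\begin{cor}\label{mean}
Let $s=T^{-2\eta}$. In all three cases,
\[
\int_{t(g)\le t_0}\#(g^{-1}V_\Z\cap s\B)\,dg\ll T^\epsilon s^5\Vol(\B).
\]
\end{cor}
\begin{proof}
Put $r=sT\rho$, so that $s\B=r\rho^{-1}D_\rho\U$. In cases (J) and (I), replace $g$ by $gh$, using the right invariance of $dg$, and average over $h$ with respect to $\nu$. Proposition \ref{margulis}, applied to $r^{-1}g^{-1}V_\Z$, bounds our integral by
\[
T^\epsilon\Big(s^5\Vol(\B)+\int_{t(g)\ll t_0}\#(g^{-1}V_\Z\cap r\U)\,dg\Big).
\]
In case (N) this bound is trivial. From the successive minima,
\[
\#(g^{-1}V_\Z\cap r\U)\ll1+rt^4+r^2t^6+r^3t^6+r^4t^4+r^5 .
\]
We always have $r^5\ll s^5\Vol(\B)$. In cases (I) and (N), \eqref{Trho} gives $r\ge t_0^4$, so the last term dominates and we are done.

In case (J), put $r_1=T\rho\geq r$, so that $\Vol(\B)\asymp Tr_1^4$. The integral of the first five terms, divided by $\Vol(\B)$, is
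\[
\ll T^{-1}\big(r_1^{-4}+r_1^{-3}t_0^2+r_1^{-2}t_0^4+r_1^{-1}t_0^4+t_0^2\big)\ll T^{-48\eta}+T^{-34\eta}+T^{-20\eta}+T^{-1/4},
\]
by \eqref{Trho} and the choice $t_0=T^{1/8+\eta}$. This is $O(s^5)$, since $s^5=T^{-10\eta}$.
\end{proof}

\subsection{Proof of the smooth counting theorem}
\begin{customproof}{Theorem \ref{smooth}}
By a partition of unity, we may assume that $\psi$ is as in \S\ref{local}. By Proposition \ref{cusp}, we may restrict \eqref{average} to $t(g)\le t_0$. Let $\lambda_1\le\dots\le\lambda_5$ be the successive minima of $g^{-1}V_\Z$ with respect to $\B$. Call such a $g$ \textit{good} if $\lambda_5\le T^{-\eta}$, and \textit{bad} otherwise.

For all $x>0$ we have $\#(g^{-1}V_\Z\cap x\B)\asymp\prod_j\max(1,x/\lambda_j)$. Compare a fixed $x=C$ with $x=s$. If $g$ is bad, the fifth factor changes by $O(T^\eta)$, and each of the others by $O(1/s)$. So Corollary \ref{mean} gives
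\[
\int_{g\text{ bad}}\#(g^{-1}V_\Z\cap C\B)\,dg\ll T^{\eta}s^{-4}\cdot T^\epsilon s^5\Vol(\B)=T^{\epsilon-\eta}\Vol(\B).
\]
By \eqref{volume}, the bad $g$ contribute $o(XY)$ to \eqref{average}. The integrand is always $\gg\Vol(\B)$, so they also have measure $o(1)$. Hence the good $g$ have measure $2\zeta(2)+o(1)$.

Let $g$ be good. Then $V_\Z$ has a basis $v_1,\dots,v_5$ lying in $O(T^{-\eta})g\B$. Tile $V_\R$ by translates of the half-open parallelepiped spanned by the $P^2v_j$, with vertices in $P^2V_\Z$. The function $f\mapsto W(g^{-1}f)$ varies by $O(P^2T^{-\eta})=O(T^{-\eta/2})$ on each tile. The tiles meeting its support lie in $O(1)g\B$, where coefficients are $O(Tt_0^4)=o(T^3)$. So the integral points of each such tile form a block, and their number is the volume of the tile. By Lemma \ref{generic}, the condition $f\in V_\Z^*$ changes mean values on blocks by $o(1)$. Thus, uniformly for good $g$,
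\[
\phi_-\int W+o(\Vol\,\B)\le\sum_{f\in V_\Z^*}\phi(f)W(g^{-1}f)\le\phi_+\int W+o(\Vol\,\B).
\]
Inserting this into \eqref{average} and using \eqref{volume} proves the theorem.
\end{customproof}

\section{Asymptotic estimates and the sieve}\label{sec4}
\subsection{From smooth functions to rectangles}\label{rect}
\begin{customproof}{Theorem \ref{blocks}}
By Theorem \ref{smooth}, it is enough to show that a small neighborhood in $\RR$ of the complement of $\Omega^{(0)}\cup\Omega^{(1)}$ carries only a small multiple of $XY$ orbits. We use the count by naive height \cite[Theorem 1.6 and Lemma 2.3]{BS}. It says that the number of orbits in $V_\Z^*\cap V^{(i)}$ with $\max(|I|^3,J^2/4)<N$ is asymptotic to $c_i$ times the area of the corresponding set of $(I,J)$. In particular it is $O(N^{5/6})$.

In case (N), apply this to a region containing $\RR$. The lower bound of Theorem \ref{smooth}, with $\phi=1$, already accounts for the whole of this asymptotic as the support of $\psi$ exhausts $\Omega^{(i)}$. The claim follows.

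In case (J), we claim that there is an $\ell_0>0$ with the following property. For all large pairs $(X',Y)$ satisfying \eqref{range} and $Y^2\le\ell_0X'^3$, the number of orbits with $X'/2\le|I|\le X'$ and $J\ll Y$ is $O(X'Y)$. Indeed, otherwise some sequence of pairs in case (J) would contradict Theorem \ref{smooth}. Sum this bound over dyadic $X'\le\gamma X$, and use the count by naive height for $I\ll Y^{2/3}$. The number of orbits with $|I|\le\gamma X$ and $J\ll Y$ is then $O(\gamma XY+Y^{5/3})$, and $Y^{5/3}=o(XY)$.

In case (I), the same argument shows that the number with $I\ll X$ and $|J|\le\gamma Y$ is $O(\gamma XY+X^{5/2})$, and $X^{5/2}=o(XY)$. Letting $\gamma\to0$ completes the proof.
\end{customproof}

Theorem \ref{classes} follows by applying Theorem \ref{blocks} to the characteristic functions of the generic and the non-generic forms, and using Lemma \ref{generic}.

\subsection{The uniformity estimate}
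For $p\ge5$, say that $f$ is \textit{degenerate at $p$} if $p$ divides both $I(f)$ and $J(f)$, or if $f$ is a constant times a square modulo $p$. Either condition implies $p^2\mid\Delta(f)$. If $p\mid\Delta(f)$ and $f$ is not degenerate at $p$, then $f$ has one double root and two simple roots modulo $p$.

\begin{lemma}\label{geom}
The number of orbits in $V_\Z^*$ with $I\ll X$ and $J\ll Y$ that are degenerate at some $p>P$ is $o(XY)$.
\end{lemma}
\begin{proof}
We follow Ekedahl's argument, with attention to uniformity. The polynomials $R=b^3+8a^2d-4abc$ and $R'=d^3+8e^2b-4edc$ vanish on constant multiples of squares. Let $(U_1,U_2)$ be either of the coprime pairs $(I,J)$ and $(R,R')$. Divide a block into cubes of side $P$ in the coordinates $k_j$. By Theorem \ref{blocks}, it suffices to show that each cube contains $O(P^4)$ forms at which $U_1$ and $U_2$ have a common prime factor $p>P$.

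Choose $v=\sum k_jv_j$, with bounded integers $k_j$, such that $U_1(v)U_2(v)\ne0$. The cube is a union of $O(P^4)$ progressions with difference $v$ and length at most $P$. The resultant
\[
r(f)={\rm Res}_n\big(U_1(f+nv),U_2(f+nv)\big)
\]
is a nonzero polynomial in $f$ of bounded degree, and it is constant on each progression. It vanishes at $O(P^4)$ points of the cube.

A nonzero integer of size $T^{O(1)}$ has $O(1)$ prime factors greater than $P$. So on a progression with $r(f)\ne0$ only $O(1)$ primes $p$ can occur, and each $p\nmid U_1(v)$ occurs at $O(1)$ points. There remain the $O(1)$ primes $p>P$ dividing $U_1(v)$. For each of them, $U_1$ is a nonzero polynomial in the $k_j$ modulo $p$, because the $v_j$ are a basis of $V_\Z$. So it vanishes modulo $p$ at $O(P^4)$ points of the cube.
\end{proof}

For $\Delta(f)\neq0$, let $m_p(f)$ be the number of $\gamma\in\PGL_2(\Z_p)\backslash\PGL_2(\Q_p)$ with $\gamma f\in V_{\Z_p}$. Put $m(f)=\prod_pm_p(f)$. Since $\PGL_2$ has class number one, $m(f)$ is the number of $\gamma\in\Gamma\backslash\PGL_2(\Q)$ with $\gamma f\in V_\Z$. In particular, the rational class of $f$ contains at most $m(f)$ integral orbits.

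\begin{lemma}\label{models}
Let $f\in V_\Z$ have $\Delta(f)\ne0$, and put $n={\rm ord}_p\Delta(f)$. Then $m_p(f)$ is bounded in terms of $p$ and $n$, and equals $1$ if $n\le1$. If $p\ge5$ and $f$ is not degenerate at $p$, then:
\begin{itemize}
\item[\textnormal{(a)}] $m_p(f)\le1+n/2$;
\item[\textnormal{(b)}] $z^2=uf(x,y)$ is soluble over $\Q_p$ for every $u\in\Z_p^\times$;
\item[\textnormal{(c)}] if $n\ge3$, then $f$ is $\PGL_2(\Q)$-equivalent to an integral form that is degenerate at $p$.
\end{itemize}
\end{lemma}
\begin{proof}
Each coset is represented by ${\rm diag}(1,p^k)\gamma_0$ with $k\ge0$ and $\gamma_0\in\GL_2(\Z_p)$. It is determined by $k$ and by the first row of $\gamma_0$ in ${\mathbb P}^1(\Z/p^k)$. It is counted by $m_p(f)$ exactly when the first two coefficients of $\gamma_0f$ are divisible by $p^{2k}$ and $p^k$. Since $\Delta$ lies in the ideal $(a,b^2)$, this forces $2k\le n$. The first assertion follows.

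If $f$ is not degenerate and $k\ge1$, the first row reduces to the unique double root of $f$ modulo $p$. That point is a simple root of the derivative of $f$, so by Hensel's lemma the row is determined in ${\mathbb P}^1(\Z/p^k)$. This gives (a).

Part (b) is clear if $n=0$, since a smooth genus one curve over $\F_p$ has a point. Otherwise $f\equiv l^2q\pmod p$ with $l$ linear and $q$ separable. The form $uq$ is a nonzero square at $(p\pm1)/2\ge2$ points of ${\mathbb P}^1(\F_p)$. At one of them $l\ne0$, and Hensel's lemma applies.

For (c), use $\Gamma$ to arrange that $p\mid a$ and $p\mid b$. Then $p\nmid c(d^2-4ce)$, and $\Delta\equiv-4ac^3(d^2-4ce)\pmod{p^2}$, so $p^2\mid a$. Now $\Delta\equiv c^2(b^2-4ac)(d^2-4ce)\pmod{p^3}$, so $p^3\mid b^2-4ac$. The equivalent form $(a/p^2,b/p,c,pd,p^2e)$ is therefore a constant times a square modulo $p$.
\end{proof}

For $n=2$ we need the cohomological description of quartic forms. Let $E:y^2=x^3+Ax+B$ be an elliptic curve over a field $K$ of characteristic zero. We use the following facts.
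\begin{itemize}
\item[(D1)] The $\PGL_2(K)$-classes of forms with invariants $(-48A,-1728B)$ correspond to the zeros of the obstruction map $\ob:H^1(K,E[2])\to{\rm Br}(K)$. Their stabilizers are isomorphic to $E(K)[2]$. Forms with a linear factor give the trivial class, and $K$-soluble forms give the Kummer image of $E(K)$. See \cite[\S3.1]{BS} and \cite{CFOSS}.
\item[(D2)] We have $\ob(\xi+\xi')=\ob(\xi)+\ob(\xi')+\xi\cup\xi'$, where $\cup$ is induced by the Weil pairing. This is due to Zarhin; see \cite[\S4]{ON}.
\item[(D3)] If $K=\Q_p$ and $A,B\in\Z_p$, every soluble class contains a form in $V_{\Z_p}$. See \cite[Lemmas 3--5]{BSD} and \cite[\S3.1]{BS}.
\end{itemize}

\begin{proposition}\label{switch}
Let $I,J\in\Z$, and let $p\ge5$ satisfy $p\nmid I$ and ${\rm ord}_p(4I^3-J^2)=2$. Let $E$ be the curve $y^2=x^3-27Ix-27J$. Then there are at least $\frac12\#\Sel_2(E)$ orbits in $V_\Z^*$ that have invariants $(6^4I,6^6J)$ and are degenerate at $p$.
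\end{proposition}
\begin{proof}
Let $u\in\Z_p^\times$ be a nonsquare. Let $L,L'\subset H^1(\Q_p,E[2])$ be the Kummer images for $E$ and for its quadratic twist by $u$. Each is its own annihilator under the local Tate pairing. By (D1) applied to the two curves, $L$ consists of the classes of forms $f$ that are soluble, and $L'$ of those for which $uf$ is soluble. So $\ob$ vanishes on $L\cup L'$, and by (D3) each class in $L\cup L'$ contains a $p$-integral form.

One of the two curves is a Tate curve $\Q_p^\times/q^\Z$ with ${\rm ord}_p\,q=2$. The intersection $L\cap L'$ is the Kummer image of the norms of its points over $\Q_p(\sqrt u)$, by \cite[Proposition 7]{Kr} or \cite[Lemma 2.9]{MR}. These norms are the elements of even valuation. Hence $L\cap L'$ has index $2$ in each of $L$ and $L'$.

Define ${\mathcal S}_0\subset\Sel_2(E)\subset{\mathcal S}_1$ by imposing the usual local conditions away from $p$, and the conditions $L\cap L'$ and $L+L'$ respectively at $p$. These two conditions are annihilators of each other. By Poitou--Tate duality (compare \cite[Lemma 3.2]{MR}), the image of ${\mathcal S}_1$ in the group $(L+L')/(L\cap L')$ of order $4$ is its own annihilator. Thus $[{\mathcal S}_1:{\mathcal S}_0]=2$, and ${\mathcal S}_1\setminus{\mathcal S}_0$ has at least $\frac12\#\Sel_2(E)$ elements.

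Let $\xi$ be one of them. Its obstruction vanishes at every place other than $p$, so it vanishes by the reciprocity law for the Brauer group. Suppose that $\xi_p=l+l'$ with $l\in L\setminus L'$ and $l'\in L'\setminus L$. Then (D2) gives $l\cup l'=0$. So $l'$ annihilates $L$, which contradicts $l'\notin L$. Therefore $\xi_p$ lies in exactly one of $L$ and $L'$.

It follows that $\xi$ is represented by a rational form which has an integral model at every prime. As $\PGL_2$ has class number one, $\xi$ is represented by some $f\in V_\Z$ with invariants $(6^4I,6^6J)$. Since $\xi\ne0$, we have $f\in V_\Z^*$. Only one of $f$ and $uf$ is soluble over $\Q_p$, so $f$ is degenerate at $p$ by Lemma \ref{models}(b). Distinct $\xi$ give distinct orbits.
\end{proof}

\begin{customproof}{Theorem \ref{unif}}
We prove the estimate for $(I/X,J/Y)$ in any fixed rectangle. The condition $p^2\mid\Delta$ has density $O(p^{-2})$ modulo $p^2$, and a block has side $P^2$. So the proportion of a block with $p^2\mid\Delta$ for some $p\in(Q,P]$ is $O(1/Q)$. By Theorem \ref{blocks}, these primes account for $O(XY/Q)+o(XY)$ orbits. It remains to show that the primes $p>P$ account for $o(XY)$.

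Fix a large $Q'$. Choose $n$ so that the forms with $p^n\mid\Delta$ for some $p\le Q'$ have density at most $1/Q'$. Discard these forms, the forms with $p^2\mid\Delta$ for some $p\in(Q',P]$, and the forms degenerate at some $p>P$. By Theorem \ref{blocks} and Lemma \ref{geom}, we have discarded $O(XY/Q')+o(XY)$ orbits.

Let $f$ be a remaining form. Since $\Delta(f)\ll T^6$, we have $\sum_{p>P}{\rm ord}_p\Delta(f)\ll1$. Lemma \ref{models} then shows that $m(f)\ll_{Q'}1$, and that $f$ is soluble at every $p>Q'$. So it is enough to count rational classes of remaining forms.

If $p^3\mid\Delta(f)$ for some $p>P$, the class of $f$ contains a form degenerate at $p$. By Lemma \ref{geom} there are $o(XY)$ such classes.

Otherwise the invariants $(I,J)$ of $f$ satisfy the hypotheses of Proposition \ref{switch} at some $p>P$. By (D1), the form $36f$ defines an element of $H^1(\Q,E[2])$, and this element determines the class of $f$. It satisfies the Selmer conditions at all primes greater than $Q'$. The groups $H^1(\Q_v,E[2])$ have bounded order, so there are $O_{Q'}(\#\Sel_2(E))$ such elements. By Proposition \ref{switch} and Lemma \ref{geom}, the sum of $\#\Sel_2(E)$ over all these pairs $(I,J)$ is $o(XY)$.

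Letting $Q'\to\infty$ completes the proof.
\end{customproof}

\subsection{Infinitely many congruence conditions}
Following \cite{BS}, call $\phi=\prod_p\phi_p$ \textit{acceptable} if two conditions hold. First, each $\phi_p:V_{\Z_p}\to[0,1]$ is $\PGL_2(\Z_p)$-invariant and is locally constant outside a closed set of measure zero. Second, for all large $p$, we have $\phi_p(f)=1$ whenever $p^2\nmid\Delta(f)$.

\begin{theorem}\label{weights}
For every fixed acceptable $\phi$ and every compact rectangle $\RR$,
\[
N^{(i)}(\phi,1_\RR)=c_i\Vol(\RR\cap\Omega^{(i)})\,XY\prod_p\int_{V_{\Z_p}}\phi_p(f)\,df+o(XY).
\]
\end{theorem}
\begin{proof}
The product $\prod_{p\le Q}\phi_p$ can be approximated in mean, from above and below, by periodic functions. So its mean values on blocks tend uniformly to $\prod_{p\le Q}\int\phi_p$, and Theorem \ref{blocks} gives the formula for this product. For large $Q$, it agrees with $\phi$ unless $p^2\mid\Delta$ for some $p>Q$. Apply Theorem \ref{unif} and let $Q\to\infty$.
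\end{proof}

\section{The average size of the 2-Selmer group in a box}\label{sec5}
For each prime $p$, let $\Sigma_p\subset\Z_p^2\setminus(p^4\Z_p\times p^6\Z_p)$ be a closed set of positive measure whose boundary has measure zero. Suppose that, for all large $p$, it contains every $(A,B)$ with $p^2\nmid4A^3+27B^2$. The set ${\mathcal E}$ of elliptic curves $E_{A,B}$ with $(A,B)\in\Sigma_p$ for all $p$ is then called a \textit{large family}. Examples are all elliptic curves, the semistable curves, and any nonempty family defined by finitely many congruences. Write ${\mathcal E}(X,Y)$ for the set of members with $|A|\le X$ and $|B|\le Y$. Theorem \ref{main} is a special case of the following.

\begin{theorem}\label{large}
For every large family ${\mathcal E}$, the average size of $\Sel_2(E)$ over ${\mathcal E}(X,Y)$ tends to $3$ in the range \eqref{range}.
\end{theorem}

\subsection{Counting the curves of a large family}
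\begin{proposition}\label{curves}
We have $\#{\mathcal E}(X,Y)=4XY\prod_p\Vol(\Sigma_p)+o(XY)$.
\end{proposition}
\begin{proof}
Put $D=4A^3+27B^2$. There are $o(XY)$ pairs in the box with $ABD=0$, and we ignore them. It suffices to show that $O(XY/Q)+o(XY)$ of the other pairs have $p^2\mid D$ for some $p>Q$. Since $P^2\le\min(X,Y)$, the primes $p\le P$ contribute $O(XY/Q)$. For $p>P$ there are three possibilities.

If $p\mid A$, then $p\mid B$. Such pairs number $O(XY/P)$.

Suppose that $p\nmid A$ and $p^3\mid D$. If $X^3\ge Y^2$, then $p\ll X$, and for each $B$ the integer $A$ lies in at most three classes modulo $p^3$. This gives $O\big(Y\sum_{P<p\ll X}(X/p^3+1)\big)=o(XY)$ pairs. If $X^3<Y^2$, then $p\ll Y^{2/3}$, and we argue in the same way with $A$ fixed.

Finally, suppose that $p\nmid A$ and $p^2\,\|\,D$. Proposition \ref{switch}, with $(I,J)=(-3A,-27B)$, attaches to $(A,B)$ at least one orbit that is degenerate at $p$. This orbit determines $(A,B)$. By Lemma \ref{geom} there are $o(XY)$ such pairs.
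\end{proof}

\subsection{Proof of Theorem \ref{large}}
Put $\phi_p(f)=1/m_p(f)$ if $\Delta(f)\neq0$, $f$ is soluble over $\Q_p$, and $f$ has invariants $(-48A,-1728B)$ with $(A,B)\in\Sigma_p$. Put $\phi_p(f)=0$ otherwise. The product $\phi=\prod_p\phi_p$ is acceptable, by Lemma \ref{models}; this is the weight used in \cite[\S3]{BS}.

By (D1) and (D3), the nontrivial elements of $\Sel_2(E_{A,B})$ correspond to the rational classes of locally soluble forms in $V_\Z^*$ with invariants $(-48A,-1728B)$. Over the integral orbits in one such class, the sum of $1/(m(f)\#\Aut_\Z(f))$ is $1/\#E_{A,B}(\Q)[2]$. The forms that are soluble over $\R$ are those of types $0$, $1$ and $2+$. Hence, with $\RR=[-48,48]\times[-1728,1728]$,
\begin{equation}\label{selmer}
\sum_{E\in{\mathcal E}(X,Y)}\frac{\#\Sel_2(E)-1}{\#E(\Q)[2]}=\sum_{i\in\{0,1,2+\}}N^{(i)}(\phi,1_\RR).
\end{equation}
If $E(\Q)[2]\ne0$, the corresponding forms are not generic. By Lemma \ref{generic} and Theorem \ref{blocks}, removing the denominators on the left changes the sum by $o(XY)$.

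The local mass formula \cite[Proposition 3.9]{BS} states that
\[
\int_{V_{\Z_p}}\phi_p=\Big|\frac{2^{10}}{27}\Big|_p(1-p^{-2})\int\frac{\#\big(E(\Q_p)/2E(\Q_p)\big)}{\#E(\Q_p)[2]}\,dI\,dJ,
\]
where $E=E_{A,B}$ and $(I,J)=(-3A,-27B)$ runs over the image of $\Sigma_p$. The integrand equals $|2|_p^{-1}$, and $dI\,dJ=|81|_p\,dA\,dB$. Therefore
\[
\prod_p\int_{V_{\Z_p}}\phi_p=\frac1{2^9\cdot3\cdot\zeta(2)}\prod_p\Vol(\Sigma_p).
\]
We have $c_0+c_{2+}=c_1=\zeta(2)/27$, and the sets $\Omega^{(0)}=\Omega^{(2+)}$ and $\Omega^{(1)}$ partition $\R^2$ up to a null set. Also $\Vol(\RR)=4\cdot2^{10}\cdot81$. Theorem \ref{weights} and \eqref{selmer} now give
\[
\sum_{E\in{\mathcal E}(X,Y)}\big(\#\Sel_2(E)-1\big)=8XY\prod_p\Vol(\Sigma_p)+o(XY).
\]
By Proposition \ref{curves}, the right side is $(2+o(1))\,\#{\mathcal E}(X,Y)$. This proves Theorem \ref{large}, and hence Theorem \ref{main}. Corollary \ref{heights} is the case $X=Y^\kappa$. $\Box$

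\end{document}
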